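\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\scr}[1]{\mathscr{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{The algebraic moduli space of Fano fibrations}
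\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a quasi-projective moduli space of polystable Fano fibrations over a fixed polarised projective manifold, as conjectured by Dervan and Sektnan. The fibres are arbitrary K-semistable Fano varieties, so they may be singular and their automorphism groups may jump. We also show that a natural determinant line bundle on the moduli space is ample. When the base is a curve, the moduli space is projective over the space of maps from the curve to the K-moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Slope-stable vector bundles on a projective manifold have both an analytic and an algebraic moduli theory. The Hermite-Einstein equation produces a Hausdorff complex space with a K\"ahler metric. Geometric invariant theory (GIT) shows that this space has finitely many components and is quasi-projective, and over a curve the polystable bundles complete it to a projective variety; see \cite{HL}.

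Dervan and Sektnan \cite{DS1,DS2} proposed an extension of this picture from projective bundles to general polarised fibrations over a fixed base. They introduced optimal symplectic connections, which take the place of Hermite-Einstein metrics, and a notion of stability, which takes the place of slope stability. They conjectured that polystable fibrations, possibly singular, have a separated quasi-projective moduli space \cite[Conjecture 1.6]{DS2}, and they singled out the case of Fano fibres.

The analytic side was developed by Ortu \cite{Ort1,Ort2}, who constructed a Hausdorff complex space parametrising holomorphic submersions with an optimal symplectic connection. Her construction requires a discrete relative automorphism group, and a degeneration to a submersion whose fibres have constant scalar curvature metrics and isomorphic automorphism groups. She observed that K-semistable fibres have to be allowed, and she asked for an algebro-geometric construction which would give a variety and admit singular fibres \cite[\S1]{Ort2}. We give such a construction for Fano fibrations.

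More precisely, let $B$ be a connected projective manifold of dimension $n\ge1$ with an ample line bundle $L$. By a \emph{Fano fibration} we mean a $\bb{Q}$-Gorenstein family $\pi:X\to B$ of K-semistable klt Fano varieties, polarised by $H=-K_{X/B}$. Its numerical invariants are the dimension $m\geq1$ and the volume $v$ of the fibres, and the pair
\[
d=(d_1,d_2)=\left(H^{m+1}\cdot L^{n-1},\ H^{m+2}\cdot L^{n-2}\right),
\]
where $d_2$ is omitted if $n=1$. Isomorphisms of fibrations are always over $B$. The stack of Fano fibrations carries the $\bb{Q}$-line bundles
\[
\Lambda_0=-\langle H^{m+1},L^n\rangle,\qquad \Lambda_1=-\langle H^{m+2},L^{n-1}\rangle,
\]
defined by Deligne pairings. We prove the following.

\begin{theorem}\label{Thm:main}
Fix $(B,L)$ and the invariants $m,v,d$.
\begin{enumerate}
\item The semistable Fano fibrations with these invariants form a bounded family.
\item Those which specialise to a polystable fibration form an open substack $\scr{P}$ of finite type, and $\scr{P}$ has a good moduli space $\m{M}$. The space $\m{M}$ is a quasi-projective scheme, whose closed points are the isomorphism classes of polystable Fano fibrations.
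\item For $j\gg0$, the $\bb{Q}$-line bundle $j\Lambda_0+\Lambda_1$ descends to an ample $\bb{Q}$-line bundle on $\m{M}$.
\item If $B$ is a curve, then $\scr{P}$ is the stack of all semistable fibrations, and the natural morphism $\m{M}\to\Hom(B,M)$ is projective, where $M$ is the K-moduli space of the fibres.
\end{enumerate}
\end{theorem}

Here $X$ specialises to $X'$ if $X'$ lies in the closure of the point of the stack defined by $X$. For vector bundles, the condition in (ii) corresponds to the Jordan-H\"older factors being locally free. The theorem implies that $\Aut(X/B)$ is reductive when $X$ is polystable, and that over a curve a semistable fibration has a unique polystable specialisation.

We now recall briefly the stability condition. A $\bb{C}^*$-equivariant degeneration $(\m{X},\m{H})$ of $X$ over $B$ gives a test configuration for $(X,H+jL)$, whose Donaldson-Futaki invariant has an expansion $j^nW_0+j^{n-1}W_1+\cdots$. The first coefficient is non-negative because the fibres are K-semistable. Stability concerns the sign of $W_1$ when $W_0=0$. Like K-stability, this condition is a limit of GIT conditions, with no bound on the exponent of the degeneration. Our approach is to show that it is nevertheless equivalent to a single GIT condition. There are three steps.

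The first step, in \S\ref{Subsec:bundle}, is the main new ingredient. We construct a vector bundle $\m{E}$ on the K-moduli stack whose second Chern character is numerically a positive multiple of $\pi_*H^{m+2}$, up to a class pulled back from $M$. The bundles $\End(\pi_*\m{O}(kH))$ have this property asymptotically in $k$. We remove the error by combining a Fej\'er-Jackson kernel estimate on the automorphism groups of the fibres with a general position argument in the style of Serre's splitting theorem.

The second step, in \S\ref{Subsec:comparison}, identifies stability of a fibration with slope stability of the pull-back of $\m{E}$ to $B$, decorated with finitely many tensors. It shows in particular that one only needs to test degenerations which are families of K-semistable Fano varieties outside codimension two in $B$. Over a curve, this proves \cite[Conjecture 1.5]{DS2}.

The third step, in Section \ref{Sec:construction}, is the construction of the quotient. Over a curve we adapt Schmitt's GIT construction for decorated bundles \cite{Sch}; closely related spaces of gauged maps are constructed without GIT by Halpern-Leistner and Fernandez Herrero \cite{HF}. In higher dimensions we prove that a fibration is polystable if and only if its restriction to any smooth divisor of large degree is. The proof uses elementary modifications, as in the restriction theorems of Bogomolov and Langer \cite[\S7.3]{HL}, \cite{Lan}. We refer to \cite{GT} for the use of restriction to curves in the moduli theory of sheaves, and to \cite{Pus} for restriction theorems for other notions of semistability of decorated sheaves.

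Earlier algebraic moduli spaces of fibrations include those of Hashizume and Hattori \cite{HH1,HH2} for Calabi-Yau fibrations over curves, and that of Inchiostro and Zhao \cite{IZ} for log Calabi-Yau fibrations over curves. The difficulty in the Fano case comes from the positive-dimensional reductive automorphism groups of the fibres.

We treat only the anticanonical polarisation of Fano fibres, since the conjecture for arbitrary fibres contains the general K-moduli problem as the case when $B$ is a point. We do not study the existence of optimal symplectic connections, and so we do not identify Ortu's space with a subspace of $\m{M}$. Dervan and Sektnan also expected a projective compactification over the fixed base. We show in Proposition \ref{Prop:nolimit} that, in contrast with vector bundles on a curve, fibrations with integral total space and K-semistable Fano general fibre do not suffice for this, even over $\bb{P}^1$.

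\subsection*{Outline}
In Section \ref{Sec:prelim} we collect results on K-moduli and define stability of fibrations. In Section \ref{Sec:decorated} we translate stability into a condition on decorated bundles. In Section \ref{Sec:construction} we construct the moduli space. In Section \ref{Sec:line} we prove ampleness of the determinant line bundle and discuss compactness.

\section{Preliminaries}\label{Sec:prelim}
We work over $\bb{C}$. Replacing $L$ by a multiple, we assume that it is very ample. The degree of a sheaf $G$ on $B$ is $c_1(G)\cdot L^{n-1}$. We often omit pull-backs from the notation, and $C$ denotes a positive constant which may change from line to line.

\subsection{K-moduli of Fano varieties}\label{Subsec:Kmoduli}
A \emph{family of K-semistable Fano varieties} is a flat projective morphism $\pi:X\to T$ whose geometric fibres are K-semistable klt Fano varieties, and such that the reflexive powers of $\omega_{X/T}$ commute with base change. Let $\scr{K}$ be the stack of such families with fibres of dimension $m$ and volume $v$. The following theorem is the work of many authors, completed in \cite{XZ,LXZ}; see \cite{Xu} for a full account.

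\begin{theorem}
The stack $\scr{K}$ is algebraic, of finite type and with affine diagonal. It has a projective good moduli space $\phi:\scr{K}\to M$. The CM $\bb{Q}$-line bundle $\lambda=-\langle H^{m+1}\rangle$, where $H=-K_{X/T}$, descends to an ample $\bb{Q}$-line bundle on $M$.
\end{theorem}

Being a good moduli space means that $\phi_*$ is exact and $\phi_*\m{O}_{\scr{K}}=\m{O}_M$. It implies that $\phi$ is closed, and that each fibre contains a unique closed point, whose automorphism group is reductive \cite{Alp}. Since $B$ is connected, we may treat the finitely many connected components of $\scr{K}$ separately. From now on $\scr{K}$ denotes one of them, and $\m{O}_M(1)$ is a very ample multiple of $\lambda$.

Fix $r$ sufficiently divisible. Then $V_k=\pi_*\m{O}(krH)$ is a vector bundle on $\scr{K}$ for each $k\geq0$, compatible with base change, and $V_1$ generates the algebra $\bigoplus V_k$. Automorphism groups act faithfully on the fibres of $\bb{P}(V_1)$.

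Suppose that automorphism groups act faithfully on the fibres of a vector bundle on $\scr{K}$. Its frame bundle $Z$ is then an algebraic space, affine over $\scr{K}$. By Serre's criterion $Z$ is affine over $M$. Thus $\scr{K}=[Z/\mathrm{GL}]$, and $Z\to M$ is a good quotient.

We use two further properties of K-semistability. Given a basis $s_1,\dots,s_{N_k}$ of $H^0(Y,-kK_Y)$, the divisor $\frac{1}{kN_k}\sum\mathrm{div}(s_i)$ is said to be of \emph{$k$-basis type}.

\begin{theorem}\label{Thm:Kfacts}
Let $Y$ be a K-semistable Fano variety.
\begin{enumerate}
\item \cite[Theorem 1]{LX}, \cite[Lemma 3.1]{LWX} A normal ample test configuration for $(Y,-K_Y)$ with vanishing Donaldson-Futaki invariant is a family of K-semistable Fano varieties over $\bb{A}^1$.
\item \cite{FO,BJ} There are numbers $\delta_k\to1$, for $k$ large and divisible, such that $(Y,\delta_k\Delta)$ is log canonical for every $\Delta$ of $k$-basis type.
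\end{enumerate}
\end{theorem}

For a vector bundle $A$ on a smooth projective surface, define the rational number
\[
\var(A)=\frac{\ch_2(\End A)}{2(\rk A)^2}=\frac{\ch_2(A)}{\rk A}-\frac{c_1(A)^2}{2(\rk A)^2}.
\]
It is half the variance of the Chern roots. The splitting principle gives
\begin{equation}\label{Eq:var}
\var(A^\vee)=\var(A),\quad \var(A\otimes A')=\var(A)+\var(A'),\quad \var(\Sym^lA)=\frac{l(l+\rk A)}{1+\rk A}\var(A).
\end{equation}

\begin{lemma}\label{Lemma:RR}
Let $\pi:Y\to S$ be a surjective morphism from a projective variety of dimension $m+2$ to a smooth projective surface. Let $H$ be a relatively ample $\bb{Q}$-line bundle of volume $v$ on the general fibre, and suppose that $A_k=\pi_*\m{O}(kH)$ is locally free for $k$ large and divisible. Then
\[
c_1(A_k)\equiv\frac{k^{m+1}}{(m+1)!}\pi_*H^{m+1}+O(k^m),\qquad
\lim_{k\to\infty}\frac{\var(A_k)}{k^2}=\frac{H^{m+2}}{(m+1)(m+2)v}-\frac{(\pi_*H^{m+1})^2}{2(m+1)^2v^2}.
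\]
\end{lemma}
\begin{proof}
For $k\gg0$ and any line bundle $P$ on $S$ we have $\chi(S,A_k\otimes P)=\chi(Y,kH+P)$. Apply Riemann-Roch on $S$, and note that $\rk A_k=vk^m/m!+O(k^{m-1})$. The terms linear in $P$ give the first formula. The constant terms give $\ch_2(A_k)=k^{m+2}H^{m+2}/(m+2)!+O(k^{m+1})$, and the second formula follows.
\end{proof}

\subsection{Stability of fibrations}
A Fano fibration is a morphism $B\to\scr{K}$. These form an algebraic stack $\scr{F}(B)$, locally of finite type and with affine diagonal \cite{HR}. We write $\scr{F}_d(B)$ for the open and closed substack with invariants $d$.

A \emph{fibration degeneration} of $X\to B$ is a normal variety $\m{X}$ with a $\bb{C}^*$-action, an equivariant projective morphism to $B\times\bb{A}^1$ and a linearised relatively ample $\bb{Q}$-line bundle $\m{H}$, together with an equivariant identification with $(X,H)\times\bb{C}^*$ over $B\times\bb{C}^*$. These are the normalisations of the degenerations in \cite{DS2}. It is enough to consider them, because normalising does not increase the Donaldson-Futaki invariant.

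We compactify $\m{X}$ trivially over $\bb{P}^1$, and add a rational multiple of the central fibre to $\m{H}$ so that
\begin{equation}\label{Eq:normalisation}
\m{H}^{m+1}\cdot L^n=0.
\end{equation}
With the conventions of \cite{DS2}, the Donaldson-Futaki invariant is
\[
\mathrm{DF}(\m{X},\m{H}+jL)=\frac{m+n}{m+n+1}\,\mu_j\,(\m{H}+jL)^{m+n+1}+K_{\m{X}/\bb{P}^1}\cdot(\m{H}+jL)^{m+n},
\]
where $\mu_j=-K_X\cdot(H+jL)^{m+n-1}/(H+jL)^{m+n}=\frac{m}{m+n}+O(j^{-1})$. By \eqref{Eq:normalisation} it expands as $j^nW_0+j^{n-1}W_1+O(j^{n-2})$, where $W_0$ is a positive multiple of the Donaldson-Futaki invariant of the general fibre over $B$, and
\begin{equation}\label{Eq:W1}
W_1=\binom{m+n}{m+1}\left(\frac{m}{m+2}\m{H}^{m+2}+K_{\m{X}/B\times\bb{P}^1}\cdot\m{H}^{m+1}\right)\cdot L^{n-1}.
\end{equation}
In particular $W_0\ge0$. We call an open subset of $B$ \emph{big} if its complement has codimension at least two.

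\begin{definition}[{\cite{DS2}, in the form given in \cite[\S6.2]{McC}}]
A Fano fibration is
\begin{enumerate}
\item \emph{semistable} if $W_1\ge0$ for every fibration degeneration with $W_0=0$;
\item \emph{polystable} if it is semistable and every degeneration with $W_0=W_1=0$ is a product over some big open set $U$, that is, it is induced by a one-parameter subgroup of $\Aut(X|_U/U)$;
\item \emph{stable} if it is polystable and this one-parameter subgroup is always trivial.
\end{enumerate}
\end{definition}

\section{Fibrations as decorated bundles}\label{Sec:decorated}
In this section we attach to each Fano fibration a vector bundle on $B$ with finitely many tensors, and we express the stability of the fibration in terms of filtrations of this bundle.

\subsection{A vector bundle on the K-moduli stack}\label{Subsec:bundle}

\begin{theorem}\label{Thm:bundle}
There are a vector bundle $\m{E}$ on $\scr{K}$ and rational numbers $c>0$ and $c'$ with the following properties. The determinant of $\m{E}$ is trivial, automorphism groups act faithfully on its fibres, and for every morphism $S\to\scr{K}$ from a smooth projective surface
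\[
\ch_2(\m{E}|_S)=c\,H^{m+2}+c'\,(\lambda|_S)^2.
\]
\end{theorem}

The proof needs two lemmas. We write $[A:\tau]$ for the multiplicity of an irreducible representation $\tau$ in $A$.

\begin{lemma}\label{Lemma:Fejer}
Let $R$ and $R'$ be graded integral domains, finitely generated over $\bb{C}$ in degree one. Let $K$ be a compact Lie group acting on both, faithfully on $\bb{P}(R_1)$ and on $\bb{P}(R'_1)$. Fix an integer $p$ with $2p>\dim K+1$, and set $A_k=\End(R_k)^{\otimes p}$ and $A'_k=\End(R'_k)^{\otimes p}$. Then for every sufficiently large integer $b$ there is an integer $\kappa>0$ such that
\[
\frac{[A'_l:\tau]}{\dim A'_l}\le\kappa\,\frac{[A_{bl}:\tau]}{\dim A_{bl}}
\]
for all $l\ge1$ and all irreducible representations $\tau$ of $K$.
\end{lemma}
\begin{proof}
Put $e=\dim K$. For $g\in K$, let $|g|$ be the diameter of the set of eigenvalues of $g$ on $R_1$. This is the operator norm of $g-1$ in the faithful unitary representation $\End(R_1)$. Hence it is comparable to the same quantity for $R'_1$, and the Haar measure of $\{|g|\le t\}$ is comparable to $t^e$ for $0<t\le2$. Set
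\[
\varphi_k(g)=|\tr(g|R_k)|/\dim R_k,
\]
so that $\varphi_k^{2p}$ is the character of $A_k$ divided by its dimension.

The eigenvalues of $g$ on $R_k$ are products of $k$ eigenvalues on $R_1$, so $\varphi_k(g)\ge1-k|g|$. For an upper bound, take an eigenvector of $g$ in $R_1$ with eigenvalue $z$. Multiplication by it embeds $R_k$ in $R_{k+1}$, so
\[
|\tr(g|R_{k+1})-z\tr(g|R_k)|\le\dim R_{k+1}-\dim R_k\le Ck^{-1}\dim R_k.
\]
Applying this to two eigenvalues at distance $|g|$ gives $\varphi_k(g)\le C(1+k|g|)^{-1}$. Therefore
\[
C^{-1}k^{-e}\le\int_K\varphi_k^{2p}\le Ck^{-e},\qquad\int_K|g|\,\varphi_k^{2p}\le Ck^{-e-1},
\]
and the same holds for $R'$. By orthogonality of characters, $[A'_l:\tau]/\dim A'_l\le Cl^{-e}\dim\tau$.

We may assume that $\tau$ occurs in $A'_l$. Then the eigenvalues of $g$ on $\tau$ are within $Cl|g|$ of $1$, so
\[
\frac{[A_k:\tau]}{\dim A_k}=\int_K\varphi_k^{2p}\,\mathrm{Re}\tr(g|\tau)\ge\left(C^{-1}k^{-e}-Clk^{-e-1}\right)\dim\tau.
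\]
If $k=bl$ and $b\ge2C^2$, the right-hand side is at least $(2C)^{-1}(bl)^{-e}\dim\tau$.
\end{proof}

\begin{lemma}\label{Lemma:Serre}
Let $A$ and $A'$ be vector bundles on $\scr{K}$. Suppose that $A'_x$ is a quotient of $A_x$, as a representation of $\Aut(x)$, for every closed point $x$. Then for any $e>\dim M$ there is a surjection
\[
\bigoplus_{i=1}^eA\otimes\m{O}_M(-a_i)\longrightarrow A'
\]
for some integers $a_i$.
\end{lemma}
\begin{proof}
We choose the maps one at a time. Let $M'\subseteq M$ be the image of the support of the cokernel of the maps chosen so far; it is closed. Pick a point in each irreducible component of $M'$, and let $x_1,\dots,x_k$ be the closed points of $\scr{K}$ above these. Since $\phi_*$ is exact, $\phi_*\m{H}om(A,A')$ surjects onto the skyscraper sheaf $\bigoplus_j\Hom_{\Aut(x_j)}(A_{x_j},A'_{x_j})$. By Serre vanishing, for $a\gg0$ there is a map $A\otimes\m{O}_M(-a)\to A'$ which is surjective at each $x_j$, and hence on the whole fibre of $\phi$ through $x_j$. Adding this map lowers the dimension of $M'$. After $\dim M+1$ steps $M'$ is empty.
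\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:bundle}]
We regard $\lambda^2$, and $\var(A)$ for each vector bundle $A$ on $\scr{K}$, as $\bb{Q}$-valued functions on the set of morphisms from smooth projective surfaces to $\scr{K}$. They span a finite-dimensional $\bb{Q}$-vector space, because they are given by classes in the finite-dimensional space $H^4_{\mathrm{GL}}(Z,\bb{Q})$, where $Z$ is the frame bundle of $V_1$. By Lemma \ref{Lemma:RR}, $\var(V_k)/k^2$ converges pointwise to a function $q$, which is a positive rational multiple of $H^{m+2}$ plus a rational multiple of $\lambda^2$. Finitely many evaluations give coordinates on our vector space, and $q$ takes rational values. So $q$ belongs to this space and the convergence takes place in it.

Let $\mathsf{N}$ be the quotient of this space by $\bb{Q}\lambda^2$, and let $\m{C}\subseteq\mathsf{N}_{\bb{R}}$ be the convex cone generated by the classes $\var(A)$. We claim that $q$ lies in the interior of $\m{C}$. Choose bundles $U_i$ such that the classes $\var(U_i)$ form a basis of $\mathsf{N}$, and put $U=V_1\otimes\bigotimes_iU_i$. By \eqref{Eq:var}, $\var(U)$ is an interior point of $\m{C}$. Automorphism groups act faithfully on the fibres of $\bb{P}(U)$.

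We apply Lemma \ref{Lemma:Fejer} at each closed point $x$, with $K$ a maximal compact subgroup of $\Aut(x)$, with $R=\bigoplus V_{k,x}$ and with $R'=\Sym U_x$. The integers $p,b,\kappa$ can be chosen independently of $x$. Indeed, by Luna's slice theorem the stabilisers of closed orbits in $Z$ fall into finitely many conjugacy classes. The fixed locus of such a stabiliser has finitely many connected components, and along each component its representation on the fibres of any equivariant bundle is constant. So only finitely many points $x$ need to be considered.

For $l\geq1$ set $A=\End(V_{bl})^{\otimes p}$ and $A'=\End(\Sym^lU)^{\otimes p}$. Lemma \ref{Lemma:Serre} applies to the bundles $A^{\oplus\kappa\rk A'}$ and $A'^{\,\oplus\rk A}$. Take $e=\dim M+2$, and let $G$ be the kernel of the resulting surjection. It is a vector bundle. Since $c_1(A)=c_1(A')=0$, the class $c_1(G)$ is a multiple of $\lambda$, and in $\mathsf{N}$ we have
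\[
(e\kappa-1)\var(G)=e\kappa\var(A)-\var(A')=2p\left(e\kappa\var(V_{bl})-\frac{l(l+\rk U)}{1+\rk U}\var(U)\right).
\]
Dividing by $2pl^2$ and letting $l\to\infty$, we find that $e\kappa b^2q-\var(U)/(1+\rk U)$ lies in the closure of $\m{C}$. This proves the claim.

It follows that $q-\varepsilon\var(V_1)\in\m{C}$ for small rational $\varepsilon>0$. Being rational, this point is a non-negative rational combination of classes $\var(A)$. Clearing denominators and using \eqref{Eq:var}, we obtain a bundle $A$ such that $\var(V_1\otimes A)$ is a positive multiple of $q$ in $\mathsf{N}$. Then $\m{E}=\End(V_1\otimes A)$ has the required properties.
\end{proof}

\subsection{Admissible filtrations}\label{Subsec:filtrations}
Fix $\m{E}$ as in Theorem \ref{Thm:bundle}, of rank $N$, and a trivialisation of its determinant. As in \S\ref{Subsec:Kmoduli}, $\scr{K}=[Z/\mathrm{SL}_N]$ with $Z$ affine over $M$. The $\m{O}_M$-algebra $\m{O}_Z$ is generated by a coherent equivariant subsheaf. After replacing $\m{O}_M(1)$ by a power, this subsheaf is a quotient of $\bigoplus_{i=1}^s(\bb{C}^N)^{\otimes p_i}\otimes\m{O}_M(-1)$ for some $p_i\ge1$, because every irreducible representation of $\mathrm{SL}_N$ occurs in a positive tensor power of $\bb{C}^N$.

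Thus $\scr{K}$ is a closed substack of the stack whose $T$-points are the tuples $(h,E,\sigma_0,\dots,\sigma_s)$ of the following kind: $h:T\to M$ is a morphism, $E$ is a vector bundle of rank $N$, and
\[
\sigma_i:E^{\otimes p_i}\longrightarrow J_i,\qquad p_0=N,\quad J_0=\m{O}_T,\quad J_i=J:=h^*\m{O}_M(1)\ \text{ for }i\ge1,
\]
where $\sigma_0$ is alternating and trivialises $\det E$. We identify a Fano fibration with its tuple.

Let $P$ be a non-constant $\mathrm{SL}_N$-invariant polynomial in $\sigma_1,\dots,\sigma_s$, homogeneous of degree $k_i$ in $\sigma_i$. Then $\sum k_ip_i=Nk$ for an integer $k\geq1$. Since $\phi_*\m{O}_{\scr{K}}=\m{O}_M$, there is a section $s_P$ of $\m{O}_M(\sum k_i)$ such that on $\scr{K}$
\begin{equation}\label{Eq:invariants}
P(\sigma_1,\dots,\sigma_s)=h^*s_P\cdot\sigma_0^{k}:(\det E)^k\longrightarrow J^{\sum k_i}.
\end{equation}

Now consider a fibration over $B$. A \emph{filtration} $F$ of $E$ is a finite decreasing filtration $(F^j)_{j\in\bb{Z}}$ by saturated subsheaves. We set
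\[
\wt F=\sum_jj\rk\gr^j_FE,\qquad\deg F=\sum_jj\deg\gr^j_FE.
\]

\begin{definition}
The filtration $F$ is \emph{compatible} if, for all $i\ge0$, the tensor $\sigma_i$ vanishes on $F^{j_1}\otimes\dots\otimes F^{j_{p_i}}$ whenever $j_1+\dots+j_{p_i}>0$. For $i=0$ this says that $\wt F\le0$. It is \emph{admissible} if it is compatible and $\wt F=0$. It is \emph{split} if it is the weight filtration of a $\bb{C}^*$-action on $E$ which fixes every $\sigma_i$.
\end{definition}

Let $U$ be an open subset of $B$, or its generic point. The equivariant extensions of $E|_U$ to a bundle on $U\times\bb{A}^1$ are the Rees bundles $\sum_jt^{-j}F^j[t]$ of filtrations by subbundles. The tensors extend if and only if $F$ is compatible, and $\sigma_0$ remains a trivialisation if and only if $\wt F=0$. As $\scr{K}$ is a closed substack, we obtain a bijection between admissible filtrations of $E|_U$ by subbundles and equivariant families of K-semistable Fano varieties over $U\times\bb{A}^1$ extending $X|_U\times\bb{C}^*$. We write $\m{X}^F$ for the family given by $F$. For any admissible filtration of $E$, the family $\m{X}^F$ is defined over a big open set. By Hartogs' theorem, it is a product over a big open set if and only if $F$ is split.

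Every filtration is given by a full flag $0=E_0\subset E_1\subset\dots\subset E_N=E$ of saturated subsheaves and an integral vector of \emph{weights} $\nu=(\nu_1\ge\dots\ge\nu_N)$. Namely $F_\nu^j=E_k$, where $k$ is the number of weights which are at least $j$. Since $\deg E=0$,
\[
\wt F_\nu=\sum_k\nu_k,\qquad\deg F_\nu=\sum_{k<N}(\nu_k-\nu_{k+1})\deg E_k.
\]
We call $k$ a \emph{jump} of $\nu$ if $\nu_k>\nu_{k+1}$. The filtration $F_\nu$ is compatible if and only if
\begin{equation}\label{Eq:cone}
\nu_{k_1}+\dots+\nu_{k_{p_i}}\le0\quad\text{whenever}\quad\sigma_i(E_{k_1}\otimes\dots\otimes E_{k_{p_i}})\neq0.
\end{equation}
These conditions define a rational polyhedral cone. Only finitely many cones arise as the base, the fibration and the flag vary. We fix a finite set $\m{G}\subset\bb{Z}^N$ containing generators of all of them. Then, for a given flag, every compatible $\nu$ is a positive combination of compatible elements of $\m{G}$. If $\nu$ is admissible, so are these elements.

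\subsection{Comparison of the stability conditions}\label{Subsec:comparison}

\begin{theorem}\label{Thm:comparison}
A Fano fibration is semistable if and only if $\deg F\le0$ for every admissible filtration $F$. It is polystable if and only if, in addition, every admissible filtration of degree zero is split.
\end{theorem}

A degeneration with $W_0=0$ will agree with some $\m{X}^F$ over the generic point of $B$, but it can be arbitrarily singular over a divisor. The next proposition deals with this. For a normal polarised variety $(Y,H)$ of relative dimension $m$ over a surface $S$, put
\[
w(Y,H)=\frac{m}{m+2}H^{m+2}+K_{Y/S}\cdot H^{m+1}.
\]

\begin{proposition}\label{Prop:vertical}
Let $Y^\circ\to S$ be a family of K-semistable Fano varieties over a smooth projective surface, and let $H^\circ=-K_{Y^\circ/S}$. Let $Y$ be a normal projective variety over $S$ with a relatively ample $\bb{Q}$-line bundle $H$. Suppose that $(Y,H)$ and $(Y^\circ,H^\circ)$ agree away from finitely many points of $S$. Then
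\[
w(Y,H)\ge w(Y^\circ,H^\circ)=-\frac{2}{m+2}(H^\circ)^{m+2}.
\]
The inequality is strict if some divisor of $Y$ is mapped to a point of $S$.
\end{proposition}
\begin{proof}
Choose a sequence of blow-ups $\beta:\widetilde{S}\to S$ over the given points, such that the strict transform of $Y$ is flat over $\widetilde{S}$. Let $\widetilde{Y}$ be its normalisation, and let $\widetilde{Y}^\circ=Y^\circ\times_S\widetilde{S}$. Then $\pi:\widetilde{Y}\to\widetilde{S}$ is equidimensional, and the pull-back of $H$ is relatively ample. There is a $\beta$-exceptional $\bb{Q}$-divisor $\Psi$ such that $H'=H-\pi^*\Psi$ satisfies
\begin{equation}\label{Eq:Psi}
\pi_*(H')^{m+1}\equiv\beta^*\pi_*(H^\circ)^{m+1}.
\end{equation}
In particular $\Psi\cdot(H')^{m+1}=0$, so
\[
\Psi\cdot H^{m+1}=(m+1)v\,\Psi^2,\qquad H^{m+2}=(H')^{m+2}+\tbinom{m+2}{2}v\,\Psi^2.
\]
The identification of $H$ with $H^\circ$ determines a Weil $\bb{Q}$-divisor $D$ in the class $K_{\widetilde{Y}/\widetilde{S}}+H'$, supported over the exceptional curves. We compute $w(Y,H)$ on $\widetilde{Y}$ by the projection formula and substitute $K_{\widetilde{Y}/\widetilde{S}}=D-H+\Psi$. The terms in $\Psi^2$ cancel, which leaves
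\begin{equation}\label{Eq:w}
w(Y,H)=-\frac{2}{m+2}(H')^{m+2}+D\cdot H^{m+1}+\pi^*K_{\widetilde{S}/S}\cdot H^{m+1}.
\end{equation}

We estimate the three terms in turn. For $k$ large and divisible, consider $A_k=\pi_*\m{O}(kH^\circ)$ on $S$ and $A'_k=\pi_*\m{O}(kH')$ on $\widetilde{S}$. The sheaf $A'_k$ is reflexive because $\widetilde{Y}$ is normal and equidimensional over $\widetilde{S}$, so it is locally free. The sheaf $\beta_*\End A'_k$ has finite colength in $\End A_k$, and $R^1\beta_*\End A'_k$ has finite length. Hence $\chi(\End A'_k)\le\chi(\End A_k)$, which by Riemann-Roch means that $\var(A'_k)\le\var(A_k)$. Lemma \ref{Lemma:RR} and \eqref{Eq:Psi} now give
\[
(H')^{m+2}\le(H^\circ)^{m+2}.
\]

Next we show that $D$ is effective, using basis type divisors in the manner of \cite{BX}. Let $\Gamma\subset\widetilde{Y}$ be a prime divisor over the exceptional locus. It dominates an exceptional curve $\Sigma$. Its coefficient in $D$ is $a+\gamma$, where $a$ is the discrepancy of $\Gamma$ with respect to $\widetilde{Y}^\circ$ and $\gamma=\ord_\Gamma(H'-H^\circ)$. Let $t$ be a uniformiser of $\m{O}_{\widetilde{S},\Sigma}$. Over this ring choose a basis $s_1,\dots,s_{N_k}$ of $\beta^*A_k$ and integers $e_i$ such that the sections $t^{e_i}s_i$ form a basis of $A'_k$. Then $-\sum e_i$ is the coefficient of $\Sigma$ in the exceptional divisor $\det A'_k-\beta^*\det A_k$. The exceptional curves are numerically independent, so Lemma \ref{Lemma:RR} and \eqref{Eq:Psi} give $\sum e_i=O(k^m)$.

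Take the divisors of the $s_i$ on $\widetilde{Y}^\circ$, and put $\Delta_k=\frac{1}{kN_k}\sum\mathrm{div}(s_i)$. Since $t^{e_i}s_i$ is a regular section of $kH'$ along $\Gamma$,
\[
\ord_\Gamma\mathrm{div}(s_i)+e_i\ord_\Gamma t+k\gamma\ge0.
\]
Summing over $i$ gives $\ord_\Gamma\Delta_k\ge-\gamma-O(k^{-1})$. On the other hand, all fibres of $\widetilde{Y}^\circ$ over $\Sigma$ are the same K-semistable Fano variety, and $\Delta_k$ restricts to a divisor of $k$-basis type on a general one. By Theorem \ref{Thm:Kfacts}(ii) and inversion of adjunction, the pair $(\widetilde{Y}^\circ,\mathrm{div}(t)+\delta_k\Delta_k)$ is log canonical over the generic point of $\Sigma$. As $\ord_\Gamma t\ge1$, we obtain $a\ge\delta_k\ord_\Gamma\Delta_k$. Letting $k\to\infty$ shows that $a+\gamma\ge0$.

Finally, $H$ is nef on every divisor of $\widetilde{Y}$ lying over a point of $S$. So the last two terms of \eqref{Eq:w} are non-negative, and the inequality follows. If a divisor of $Y$ lies over a point of $S$, then $H$ is ample on it, and its strict transform occurs in $\pi^*K_{\widetilde{S}/S}$. The last term of \eqref{Eq:w} is then positive.
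\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:comparison}]
Let $F$ be admissible, so that $\m{X}^F$ is defined over a big open set $U$. It extends to a fibration degeneration: extend the bundle $V_1$ from $U\times\bb{A}^1$ to a reflexive sheaf on $B\times\bb{A}^1$, and normalise the closure of $X\times\bb{C}^*$ in its projectivisation. Let $\Sigma\subseteq U$ be a general complete intersection curve of divisors in $|L|$, and put $S=\Sigma\times\bb{P}^1$. The map $S\to M$ defined by $\m{X}^F$ factors through $\Sigma$. So $\lambda^2=0$ on $S$, the anticanonical polarisation of $\m{X}^F$ satisfies \eqref{Eq:normalisation}, and $W_0=0$. The Rees bundle on $S$ has a filtration with quotients $\gr^j_FE\boxtimes\m{O}(j)$, so its second Chern character is $\deg F$. By \eqref{Eq:W1} and Theorem \ref{Thm:bundle},
\begin{equation}\label{Eq:W1F}
W_1(\m{X}^F)=-\binom{m+n}{m+1}\frac{2}{(m+2)c}\deg F.
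\end{equation}
This proves that the conditions in the theorem are necessary.

Conversely, let $(\m{X},\m{H})$ be a fibration degeneration with $W_0=0$. We apply Theorem \ref{Thm:Kfacts}(i) to its geometric generic fibre over $B$. It shows that, over the generic point of $B$, the degeneration is an equivariant family of K-semistable Fano varieties. Hence $\m{X}$ agrees with $\m{X}^F$ over a dense open subset of $B$, for some admissible $F$. There the two polarisations differ by a multiple of the central fibre, which is zero by \eqref{Eq:normalisation}.

For general $\Sigma$, the restriction of $\m{X}$ to $S=\Sigma\times\bb{P}^1$ is a normal variety by Bertini's theorem. It agrees with $\m{X}^F$ away from finitely many points of $\Sigma\times\{0\}$. By \eqref{Eq:W1} and Proposition \ref{Prop:vertical}, $W_1(\m{X})\ge W_1(\m{X}^F)$. If equality holds, every component of the central fibre of $\m{X}$ which does not dominate $B$ has image of codimension at least two. Then over a big open set $\m{X}$ and $\m{X}^F$ are isomorphic in codimension one, compatibly with their relatively ample polarisations, so they are isomorphic. Together with \eqref{Eq:W1F}, this proves that the conditions are sufficient.
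\end{proof}

\section{Construction of the moduli space}\label{Sec:construction}
We first prove boundedness. We then construct the moduli space over a curve, and we deduce the general case by restriction.

\subsection{Boundedness}
The invariant $d_1$ determines the degree of $J=h^*\m{O}_M(1)$. Effective line bundles of fixed degree form a bounded family, so the corresponding maps $h$ form a quasi-projective scheme $\Hom_d(B,M)$. We write $\mu=(\mu_1\ge\dots\ge\mu_N)$ for the slopes of the Harder-Narasimhan filtration of $E$, repeated according to rank, and $|\mu|$ for the Euclidean norm.

\begin{lemma}\label{Lemma:HN}
There is a constant $C$, depending only on $d_1$, such that every fibration in $\scr{F}_d(B)$ has an admissible filtration $F_\nu$ with $|\nu-\mu|\le C$ and $\deg F_\nu\ge|\mu|^2-C|\mu|$.
\end{lemma}
\begin{proof}
Take a full flag refining the Harder-Narasimhan filtration. Consider the cone of vectors $\nu_1\ge\dots\ge\nu_N$ which have sum zero, satisfy \eqref{Eq:cone} and are constant on each Harder-Narasimhan factor. Minimal slopes are additive under tensor products modulo torsion \cite[Theorem 3.1.4]{HL}. So $\sigma_i(E_{k_1}\otimes\dots\otimes E_{k_{p_i}})\ne0$ implies $\mu_{k_1}+\dots+\mu_{k_{p_i}}\le\deg J_i$. Thus $\mu$ satisfies the linear conditions defining the cone up to a bounded error. By Hoffman's error bound for linear inequalities \cite{Hof}, it lies at bounded distance from the cone, and hence from an integral point $\nu$ of it. The bound is uniform because there are finitely many cones. Finally $\deg F_\nu=\langle\nu,\mu\rangle\ge|\mu|^2-C|\mu|$.
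\end{proof}

\begin{proposition}\label{Prop:bounded}
The semistable points of $\scr{F}_d(B)$ lie in an open substack of finite type.
\end{proposition}
\begin{proof}
By Theorem \ref{Thm:comparison} and Lemma \ref{Lemma:HN}, a semistable fibration has $|\mu|\le C$. If $n\ge2$, Theorem \ref{Thm:bundle} gives $\ch_2(E)\cdot L^{n-2}=cd_2+c'(h^*\lambda)^2\cdot L^{n-2}$, which takes finitely many values. Vector bundles of fixed rank with trivial determinant, bounded maximal slope and bounded $c_2\cdot L^{n-2}$ form a bounded family, by a theorem of Maruyama; see \cite[Theorem 4.4]{Lan}. So $h$ and $E$ are bounded, and therefore so are the tensors.
\end{proof}

\subsection{The moduli space over a curve}\label{Subsec:curve}
In this subsection $B$ is a curve of genus $g$. We fix a line bundle $\m{O}_B(1)$ of degree one, a large integer $l$, and a vector space $V$ of dimension $N(l+1-g)$.

Let $Q$ parametrise the fibrations in $\scr{F}_d(B)$ for which $E(l)$ is globally generated and $H^1(E(l))=0$, together with an isomorphism $V\simeq H^0(E(l))$. It is a separated scheme of finite type, obtained by adding the tensors to the product of $\Hom_d(B,M)$ with an open subset of a Quot scheme. The stack $[Q/\mathrm{GL}(V)]$ is open in $\scr{F}_d(B)$, and for $l\gg0$ it contains all semistable points.

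Let $\mathbf{T}\to\Hom_d(B,M)$ be the vector bundle with fibres
\[
\bigoplus_{i=0}^s\Hom\left(V^{\otimes p_i},H^0(J_i(p_il))\right).
\]
The tensors define an equivariant morphism $\iota:Q\to\mathbf{T}$. It is injective on points, since the kernel of $V\otimes\m{O}_B\to E(l)$ is the null space of the alternating form $\sigma_0$.

We linearise the action on $\mathbf{T}$ by $(\det V)^{-1}$. The quotient of the semistable locus $\mathbf{T}^{ss}$ is projective over $\Hom_d(B,M)$, because all $p_i$ are positive. Compatibility and weight are defined for filtrations of $V$ just as for filtrations of $E$. The Hilbert-Mumford criterion \cite[Proposition 2.5]{Kin} says that a point of $\mathbf{T}$ is semistable if and only if $\wt V^\bullet\le0$ for every filtration $V^\bullet$ compatible with it. Put $Q^{ss}=\iota^{-1}(\mathbf{T}^{ss})$.

We use the following estimate several times. Let $E$ be any bundle of rank $N$ and degree zero, let $V\subseteq H^0(E(l))$, and let $F=F_\nu$ be a filtration of $E$. Then
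\[
\dim V\cap H^0(E_k(l))\ge\chi(E(l))-h^0((E/E_k)(l))\ge\chi(E_k(l))-h^1(E(l)).
\]
So the filtration $V^j=V\cap H^0(F^j(l))$ satisfies
\begin{equation}\label{Eq:weight}
\wt V^\bullet\ge(l+1-g)\wt F+\deg F-(\nu_1-\nu_N)\,h^1(E(l)).
\end{equation}

\begin{lemma}\label{Lemma:ss}
For $l\gg0$, a point of $Q$ lies in $Q^{ss}$ if and only if the fibration is semistable.
\end{lemma}
\begin{proof}
A point of $Q^{ss}$ is a semistable fibration by \eqref{Eq:weight} and Theorem \ref{Thm:comparison}. Conversely, take a semistable fibration and a compatible filtration $V^\bullet$. Let $F^j(l)$ be the saturation of the subsheaf generated by $V^j$. Then $F=F_\nu$ is compatible, and
\[
\wt V^\bullet\le\nu_N\dim V+\sum_{k<N}(\nu_k-\nu_{k+1})h^0(E_k(l)).
\]
The right-hand side is linear in $\nu$, so it suffices to show that it is non-positive for compatible $\nu\in\m{G}$.

Subsheaves of $E$ have slope at most $C$. So there is a uniform constant $C_0$ larger than $\sum(\nu_k-\nu_{k+1})\max(\deg E_k,0)$ for all $\nu\in\m{G}$. If $h^1(E_k(l))\ne0$, then $E_k(l)$ has a Harder-Narasimhan slope which is at most $2g-2$. A semistable bundle of slope $x$ has at most $\max(x+1,0)$ sections per unit of rank, so in this case $h^0(E_k(l))\le(k-1)(l+C+1)+2g$. Therefore, for $l\gg0$, we always have
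\[
h^0(E_k(l))\le k(l+1-g)+\max(\deg E_k,-C_0).
\]
The quantity to be estimated is thus at most
\[
(l+1-g)\wt F_\nu+\sum_{k<N}(\nu_k-\nu_{k+1})\max(\deg E_k,-C_0).
\]
This is negative if $\wt F_\nu\le-1$ and $l+1-g>C_0$. It is also negative if $\deg E_k<-C_0$ at some jump. In the remaining case $F_\nu$ is admissible and the expression equals $\deg F_\nu\le0$.
\end{proof}

\begin{lemma}\label{Lemma:finite}
For $l\gg0$, the morphism $\iota:Q^{ss}\to\mathbf{T}^{ss}$ is finite.
\end{lemma}
\begin{proof}
Since $\iota$ is injective, it suffices to prove properness. Let $(T,0)$ be a smooth pointed curve with local coordinate $t$, and consider a map $T\setminus0\to Q$ whose composition with $\iota$ extends to a map $T\to\mathbf{T}^{ss}$. In particular $h$ extends to $B\times T$.

Extend $E(l)$ over $B\times T$ as the reflexive hull of the sheaf generated by $V$. This extension is locally free, and $V$ generates it away from finitely many points. So the tensors $\sigma_i$ extend, by Hartogs' theorem. Write $E'$ and $\sigma'_i$ for the restrictions to $t=0$. The limit point in $\mathbf{T}^{ss}$ is induced by the $\sigma'_i$ through the map $V\to H^0(E'(l))$. This map is injective: otherwise, giving weight one to its kernel and weight zero to the quotient would destabilise the limit point. Since $E'(l)$ is generically generated by sections, $h^1(E'(l))\le Ng$.

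Near $t=0$, the form $\sigma_0$ is a power of $t$ times a trivialisation of $\det E$. In particular $\det E'$ is trivial. We claim that $\sigma'_0\ne0$. Suppose otherwise. Then $\sigma'=(\sigma'_1,\dots,\sigma'_s)$ is non-zero by semistability, and by \eqref{Eq:invariants} it lies in the null cone of $\mathrm{SL}_N$ at the generic point of $B$. Kempf's optimal one-parameter subgroup is defined over $\bb{C}(B)$ \cite[Theorem 4.2]{Kem}. It gives a filtration $F_\nu$ of $E'$ of weight zero, with $\nu$ in a finite set depending only on $N$ and the $p_i$. The largest value of $j_1+\dots+j_{p_i}$ for which some $\sigma'_i$ is non-zero on $F_\nu^{j_1}\otimes\dots\otimes F_\nu^{j_{p_i}}$ is a negative integer $-u$.

By Ramanan-Ramanathan \cite[Proposition 1.12]{RR}, some homogeneous semi-invariant of the Levi subgroup, with character dual to $\nu$, does not vanish on this leading term of $\sigma'$. Evaluating it gives a non-zero map
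\[
\bigotimes_j(\det\gr^jE')^{-jb}\longrightarrow J^{b'},\qquad b,b'>0,\quad b|\nu|^2=b'u.
\]
Hence $\deg F_\nu\ge-|\nu|^2\deg J\ge-C$. Put $\nu'=(\max p_i)\nu+(1,\dots,1)$. Then $F_{\nu'}$ is compatible with all the $\sigma'_i$ and has weight $N$. By \eqref{Eq:weight}, the induced filtration of $V$ has weight at least $N(l+1-g)-C$, with $C$ independent of $l$. For $l\gg0$ this contradicts semistability, and the claim follows.

So $\sigma_0$ is a trivialisation, and the extended tuple is a family of Fano fibrations over $T$. Apply \eqref{Eq:weight} to the filtration of $E'$ given by Lemma \ref{Lemma:HN}. This gives
\[
0\ge|\mu|^2-C|\mu|-2(|\mu|+C)Ng,
\]
so the slopes of $E'$ are bounded independently of $l$. For $l\gg0$, the bundle $E'(l)$ is therefore globally generated with vanishing $H^1$. Then $V=H^0(E'(l))$ by dimension, and the map extends to $T\to Q^{ss}$.
\end{proof}

\begin{theorem}\label{Thm:curve}
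Let $B$ be a curve. The semistable fibrations form an open substack $\scr{F}^{ss}_d(B)$ of finite type. It has a good moduli space $\m{M}$, projective over $\Hom_d(B,M)$, on which a power of $(\det V)^{-1}$ is relatively ample. The closed points of $\scr{F}^{ss}_d(B)$ are the polystable fibrations.
\end{theorem}
\begin{proof}
By Lemma \ref{Lemma:ss}, $\scr{F}^{ss}_d(B)=[Q^{ss}/\mathrm{GL}(V)]$. By Lemma \ref{Lemma:finite}, $Q^{ss}$ has a good quotient which is finite over that of $\mathbf{T}^{ss}$. It remains to identify the closed orbits.

If an orbit is not closed in $Q^{ss}$, some one-parameter subgroup has a limit in $Q^{ss}$ outside it. This gives an admissible filtration $F$ which is not split. The subgroup fixes a semistable point, so its weight on $\det V$ is zero. Up to sign, this weight is $\sum_jj\chi(\gr^j_FE(l))=\deg F$. So the fibration is not polystable.

Conversely, suppose that the orbit is closed, and let $F$ be admissible of degree zero. By \eqref{Eq:weight} and semistability, the filtration $V^j=H^0(F^j(l))$ has weight zero. So the limit under a corresponding one-parameter subgroup exists in $\mathbf{T}^{ss}$, and hence in $Q^{ss}$. We obtain an admissible filtration $F'$ such that $F'^j(l)$ is generated by $V^j$. Then $F'^j\subseteq F^j$, and since both filtrations have weight zero they coincide. The orbit is closed, so the map $[\bb{A}^1/\bb{C}^*]\to\scr{F}_d^{ss}(B)$ defined by $F$ factors through the classifying stack of $\Aut(X/B)$. Every such map is induced by a one-parameter subgroup, so $F$ is split.
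\end{proof}

\subsection{Restriction to divisors}
We now assume that $n\ge2$. A smooth divisor $D\in|aL|$ is connected, and we polarise it by $L|_D$.

\begin{theorem}\label{Thm:restriction}
Let $\scr{U}\subseteq\scr{F}(B)$ be an open substack of finite type. There is $a_0$ such that, for every $a\ge a_0$ and every smooth $D\in|aL|$:
\begin{enumerate}
\item the restriction morphism $\scr{U}\to\scr{F}(D)$ is a monomorphism;
\item a fibration in $\scr{U}$ is semistable if its restriction to $D$ is semistable;
\item a fibration in $\scr{U}$ is polystable if and only if its restriction to $D$ is polystable.
\end{enumerate}
\end{theorem}

In this subsection, constants are independent of $a$, of $D$ and of the point of $\scr{U}$. A saturated subsheaf $G\subseteq E$ is a subbundle at the generic point of $D$. So it determines a saturated subsheaf $G_D\subseteq E|_D$ of the same rank. Restricting the map $\det G\to\bigwedge^{\rk G}E$ to $D$ shows that
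\begin{equation}\label{Eq:saturation}
\deg G_D\ge a\deg G.
\end{equation}
The next lemma says that subsheaves of $E|_D$ which are not too negative arise in this way. It does not assume that $E$ is semistable.

\begin{lemma}\label{Lemma:extension}
For every $C_1$ there is $C_2$ such that the following holds for $a\gg0$. If $G'\subseteq E|_D$ is saturated and $\deg G'\ge-C_1a$, then $G'=G_D$ for a saturated subsheaf $G\subseteq E$ with $a\deg G\ge\deg G'-C_2$.
\end{lemma}
\begin{proof}
We may assume that $0<k=\rk G'<N$. Put $\alpha=aL^n=\deg\m{O}(D)$, and let $\widehat{E}$ be the kernel of $E\to E|_D/G'$. By Grothendieck-Riemann-Roch, $c_1(\widehat{E})=-(N-k)D$ and
\[
\ch_2(\widehat{E})\cdot L^{n-2}=\ch_2(E)\cdot L^{n-2}+\deg G'+\tfrac12(N-k)a^2L^n.
\]
Let $x_1\ge\dots\ge x_N$ be the Harder-Narasimhan slopes of $\widehat{E}$. We have $\sum x_i=-(N-k)\alpha$. Since $E(-D)\subseteq\widehat{E}\subseteq E$, we also have $-\alpha-C\le x_i\le C$. Bogomolov's inequality \cite[Theorem 7.3.1]{HL} and the Hodge index theorem, applied to each Harder-Narasimhan factor, give $2(L^n)\ch_2(\widehat{E})\cdot L^{n-2}\le\sum x_i^2$. Therefore
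\begin{equation}\label{Eq:Bogomolov}
\sum_ix_i(x_i+\alpha)\ge2(L^n)\deg G'-C\ge-C\alpha.
\end{equation}
Each term on the left is at most $C\alpha$, so each is also at least $-C\alpha$. Hence each $x_i$ is at bounded distance from $0$ or from $-\alpha$. In view of their sum, for $a\gg0$ exactly $k$ of them are near $0$. So the Harder-Narasimhan filtration has a term $\widehat{G}$ of rank $k$ and of bounded degree.

Put $\varepsilon_i=x_i$ for $i\le k$ and $\varepsilon_i=x_i+\alpha$ for $i>k$. These numbers are bounded and have sum zero, so the left-hand side of \eqref{Eq:Bogomolov} equals $2\alpha\deg\widehat{G}+\sum\varepsilon_i^2$. Thus $a\deg\widehat{G}\ge\deg G'-C$.

Let $G$ be the saturation of $\widehat{G}$ in $E$. It agrees with $\widehat{G}$ at the generic point of $D$, since otherwise $\deg G\ge\deg\widehat{G}+\alpha$ would exceed the bound on degrees of subsheaves of $E$. So $G\subseteq\widehat{E}$ at that point, which means that $G_D\subseteq G'$. Both are saturated of rank $k$, so they are equal.
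\end{proof}

\begin{lemma}\label{Lemma:vanishing}
Fix $C_3$. The following holds for $a\gg0$. Let $G,G_1,G_2,\dots$ be saturated subsheaves of $E$ of degree at least $-C_3$. Then a map $G_1\to E/G$, or a map $G_1\otimes\dots\otimes G_{p_i}\to J_i$, which vanishes at the generic point of $D$ is zero.
\end{lemma}
\begin{proof}
The slopes of subsheaves of $E$ are bounded above. So the minimal slope of the source modulo torsion is bounded below, and the maximal slope of the target is bounded above. The map takes values in the reflexive hull of the target twisted by $\m{O}(-D)$, whose maximal slope tends to $-\infty$ as $a\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:restriction}]
(i) Consider two points $(h,E,\sigma)$ and $(h',E',\sigma')$ of $\scr{U}$. By Serre duality and Serre vanishing in bounded families, for $a\gg0$ the bundles
\[
J\otimes J'(-D),\qquad\m{H}om(E,E')(-D),\qquad\m{H}om(E^{\otimes p_i},J_i)(-D)
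\]
have vanishing $H^0$ and $H^1$. By cohomology and base change, the corresponding direct images vanish for families over any base. Now take an isomorphism over $D$ between two such families. The locus where $h=h'$ is cut out by sections of $J\otimes J'$, so $h=h'$. The isomorphism of bundles and its inverse extend uniquely over $B$. The extension preserves the tensors, because it does so along $D$.

(ii) An admissible filtration $F$ of $E$ induces an admissible filtration $F_D$ of $E|_D$, and $\deg F_D\ge a\deg F$ by \eqref{Eq:saturation}. The statement follows from Theorem \ref{Thm:comparison}.

(iii) Suppose first that the restriction is polystable, and let $F$ be admissible of degree zero. Then $\deg F_D=0$, and equality holds in \eqref{Eq:saturation} for every $F^j$. So $F_D$ is split. By (i) the splitting extends over $B$, and gives a split filtration $\widehat{F}$ with $\widehat{F}_D=F_D$. Hence $\deg\widehat{F}^j=\deg F^j$. This degree is bounded below, because $\widehat{F}^j$ is a direct summand of $E$. By Lemma \ref{Lemma:vanishing} the map $\widehat{F}^j\to E/F^j$ is zero. So $F=\widehat{F}$ is split.

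Now suppose that the fibration over $B$ is polystable. Fix a full flag $(E'_k)$ of $E|_D$, and write $F'_\nu$ for the associated filtrations. As $E$ is a subbundle of a sum of copies of a fixed power of $L$, we have $\deg E'_k\le Ca$. So there is a constant $C_1$ such that, if $\nu\in\m{G}$ and $\deg F'_\nu\ge0$, then $\deg E'_k\ge-C_1a$ at every jump of $\nu$. Call $k$ \emph{good} if $\deg E'_k\ge-C_1a$. For each good $k$, let $E_k\subseteq E$ be given by Lemma \ref{Lemma:extension}. By Lemma \ref{Lemma:vanishing} these subsheaves are nested. The same lemma shows that if $F'_\nu$ is admissible and all jumps of $\nu$ are good, then the $E_k$ define an admissible filtration $F_\nu$ of $E$ with $(F_\nu)_D=F'_\nu$.

Let $\nu\in\m{G}$ be admissible on $D$, with $\deg F'_\nu\ge0$. Then $a\deg F_\nu\ge\deg F'_\nu-C\ge-C$. Since $\deg F_\nu$ is an integer, it is non-negative for $a\gg0$. By polystability, $F_\nu$ is split of degree zero, and so $\deg F'_\nu=a\deg F_\nu=0$. By linearity in $\nu$, the restriction is semistable.

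Finally, let $F'_\nu$ be any admissible filtration of degree zero. Write $\nu$ as a positive combination of admissible elements of $\m{G}$. Each of these has degree zero on $D$, so its jumps are good and it has degree zero on $B$. Hence all jumps of $\nu$ are good and $\deg F_\nu=0$. Thus $F_\nu$ is split, and so is $F'_\nu$.
\end{proof}

\subsection{The moduli space of polystable fibrations}\label{Subsec:general}

\begin{proof}[Proof of Theorem \ref{Thm:main}(i), (ii) and (iv)]
Part (i) is Proposition \ref{Prop:bounded}. When $B$ is a curve, parts (ii) and (iv) follow from Theorem \ref{Thm:curve}.

Let $n\ge2$, and let $\scr{U}\subseteq\scr{F}_d(B)$ be an open substack of finite type containing all semistable points. Applying Theorem \ref{Thm:restriction} $n-1$ times, we obtain a smooth complete intersection curve $\Sigma\subset B$ for which its three conclusions hold. Restrictions to $\Sigma$ have a fixed invariant $d'$. Let $\scr{U}'\subseteq\scr{U}$ be the open substack of fibrations whose restriction to $\Sigma$ is semistable. Its points are semistable, and it contains all polystable points of $\scr{F}_d(B)$.

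The morphism $\scr{U}'\to\scr{F}^{ss}_{d'}(\Sigma)$ is a monomorphism of finite type, so it is representable, separated and quasi-finite. By Zariski's main theorem \cite[Th\'eor\`eme 16.5]{LMB} it factors as
\[
\scr{U}'\hookrightarrow\overline{\scr{U}}\longrightarrow\scr{F}^{ss}_{d'}(\Sigma),
\]
where the first map is an open immersion and the second is finite. By Theorem \ref{Thm:curve} and \cite[Lemma 4.14, Theorem 4.16]{Alp}, the stack $\overline{\scr{U}}$ has a good moduli space $\overline{\m{M}}$, which is finite over the moduli space for $\Sigma$. In particular $\overline{\m{M}}$ is quasi-projective. By finiteness, a point of $\overline{\scr{U}}$ is closed if and only if its image is closed.

Let $\m{M}\subseteq\overline{\m{M}}$ be the complement of the image of $\overline{\scr{U}}\setminus\scr{U}'$. It is open. Its preimage $\scr{P}$ is an open substack of $\scr{U}'$, and $\scr{P}\to\m{M}$ is a good moduli space. A fibre of $\overline{\scr{U}}\to\overline{\m{M}}$ lies in $\scr{U}'$ if and only if its closed point does. So the closed points of $\scr{P}$ are the fibrations in $\scr{U}$ whose restriction to $\Sigma$ is polystable. By Theorem \ref{Thm:restriction}, these are exactly the polystable fibrations.

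Every point of $\scr{P}$ specialises to a closed point. Conversely, $\scr{P}$ is open, so it contains every fibration which specialises to a polystable one. Thus $\scr{P}$ is the substack in the statement. By uniqueness of good moduli spaces, $\m{M}$ does not depend on the choice of $\m{E}$ or of $\Sigma$.
\end{proof}

\section{The determinant line bundle}\label{Sec:line}
A family of fibrations over $T$ is flat and projective of relative dimension $m+n$, with Cohen-Macaulay fibres. So the Deligne pairings $\Lambda_0$ and $\Lambda_1$ of the introduction are defined and commute with base change \cite{Elk}. They arise in the two leading terms of the CM line bundle of the total spaces $(X,H+jL)$ as $j\to\infty$. Ortu builds her line bundle on the analytic moduli space from the same expansion \cite[\S4.1]{Ort2}.

\begin{proof}[Proof of Theorem \ref{Thm:main}(iii)]
Restriction to a smooth divisor in $|aL|$ multiplies both $\Lambda_0$ and $\Lambda_1$ by $a$. By \S\ref{Subsec:general}, $\m{M}$ is open in a scheme which is finite over the moduli space for a complete intersection curve. So we may assume that $B$ is a curve.

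For a reduced divisor $D\in|aL|$, the bundle $a\Lambda_0$ is the pull-back of $\lambda\boxtimes\dots\boxtimes\lambda$ under the evaluation map $\Hom_d(B,M)\to M^{D}$. This map is injective when $\deg D>2\deg J$, and is then quasi-affine. So $\Lambda_0$ is the pull-back of an ample $\bb{Q}$-line bundle on $\Hom_d(B,M)$. It remains to show that $\Lambda_1$ descends to $\m{M}$ and is ample on the fibres of the projective morphism $\m{M}\to\Hom_d(B,M)$.

Let $T\to\scr{F}^{ss}_d(B)$ be a map from a smooth projective curve, with constant image in $\Hom_d(B,M)$. Then $\lambda^2=0$ on $B\times T$. The bundle on $T$ associated with $V$ is the direct image of $E(l)$. Since $c_1(E)=0$, Theorem \ref{Thm:bundle} and Grothendieck-Riemann-Roch give
\begin{equation}\label{Eq:degree}
c\deg_T\Lambda_1=-\ch_2(E)=\deg_T(\det V)^{-1}.
\end{equation}
A one-parameter subgroup of the automorphism group of a point defines such a map, namely $\bb{P}^1\to[\mathrm{pt}/\bb{C}^*]\to\scr{F}_d^{ss}(B)$. The subgroup acts trivially on $\det V$, so by \eqref{Eq:degree} it has weight zero on $\Lambda_1$. The automorphism groups of closed points are reductive, with a bounded number of components. Hence they act trivially on a fixed multiple of $\Lambda_1$, which therefore descends to $\m{M}$ \cite[Theorem 10.3]{Alp}.

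Every curve in a fibre of $\m{M}\to\Hom_d(B,M)$ lifts to the stack after a finite cover, by the valuative criterion for good moduli spaces \cite[Theorem A.8]{AHH}. By \eqref{Eq:degree}, on each fibre $c\Lambda_1$ is numerically equivalent to $(\det V)^{-1}$, which is ample by Theorem \ref{Thm:curve}.
\end{proof}

\subsection{Failure of compactness}
By Theorem \ref{Thm:main}(iv), a one-parameter family of semistable fibrations over a curve has a semistable limit, after base change, whenever the maps $h$ converge. When they do not, allowing finitely many arbitrary fibres need not produce a limit.

\begin{proposition}\label{Prop:nolimit}
There is a family $X_t\to\bb{P}^1$, $t\in\bb{C}^*$, of stable fibrations in cubic surfaces with the following property. Even after base change, it has no flat polarised limit $X_0\to\bb{P}^1$ such that $X_0$ is integral and its geometric generic fibre is a K-semistable Fano variety.
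\end{proposition}
\begin{proof}
Let $Y\subset\bb{P}^1\times\bb{P}^3$ be a very general hypersurface of bidegree $(4,3)$. Its fibres over $\bb{P}^1$ are cubic surfaces with at most one node, so they are K-semistable, and the smooth ones are K-stable \cite{OSS}. By a theorem of Ottem \cite[Theorem 1.1]{Ott}, the Cox ring of $Y$ is not finitely generated. So for every $r\geq1$ the ring $R=\bigoplus_{i\in\bb{Z},\,k\ge0}H^0(Y,\m{O}(i,rk))$ is not finitely generated.

Let $X_t$ be the pull-back of $Y$ by the map $s\mapsto[s:t]$. Its general fibre is K-stable, so the only admissible filtration is the trivial one. By Theorem \ref{Thm:comparison} it is polystable, and hence stable.

Suppose that a limit exists over a smooth pointed curve $(T,0)$. Let $(\m{Y},\m{H})\to S=\bb{P}^1\times T$ be the total space. It is normal, since $X_0$ is reduced. As $X_0$ is irreducible, $K_{\m{Y}/S}+\m{H}$ is $\bb{Q}$-linearly equivalent to a multiple of $X_0$, so $\m{Y}$ is $\bb{Q}$-Gorenstein. Let $o\in S$ be the point $s=t=0$, and let $\m{Y}'\to S\setminus o$ be the pull-back of $Y$. Over the generic point of $\bb{P}^1\times\{0\}$ its fibre is a smooth cubic surface. By uniqueness of K-stable limits \cite{BX}, $\m{Y}$ and $\m{Y}'$ agree over the local ring of this point. So they are isomorphic in codimension one, and near $o$ the polarisation $\m{H}$ corresponds to $\m{O}(0,1)$.

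By flat base change, the section ring of $r\m{H}$ over $\m{O}_{S,o}$ is then $R\otimes_{\bb{C}[s,t]}\m{O}_{S,o}$, for $r$ sufficiently divisible. It is finitely generated because $\m{H}$ is relatively ample. So $R/(s,t)R$ is finitely generated, and by the graded Nakayama lemma so is $R$. This is a contradiction.
\end{proof}

\end{document}
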